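# The limit law of the permanent of a random matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the logarithm of the permanent of a matrix with i.i.d. centered entries, including real Gaussian, complex Gaussian and uniform $\pm1$ entries. After normalization by $\sqrt{N!}$, the centering and the variance are exactly one third of those of the determinant. We also show that the permanental roots near the origin converge to the zeros of the Gaussian entire function.

## 1. Introduction

### Previous results

Fyodorov [Fy] began the study of the random polynomial $\operatorname{Per}(zI-X)$. Feng and Yao [FY] proved his rotated semicircle law for the GOE and GUE, and asked for the local statistics of the roots. Koehler and Leung [KL2] extended that law to Wigner matrices and found the fluctuations of the polynomial away from its roots. For independent entries, the circular law for permanental roots is due to Feng and Yao in the Gaussian case and to Han and Song in general; see [HS, §1.1.4].

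Inside the region occupied by the roots, these results describe the polynomial only on the exponential scale. Even its value at $z=0$ is the subject of well-known open problems. For an $N\times N$ matrix with i.i.d. entries, the best previous results we know are the following.

* For $\pm1$ entries, Tao and Vu [TV] proved that $|\operatorname{Per}X|=N^{(1/2+o(1))N}$ with high probability. Chen [Ch] reduced the loss in the lower bound to the exponential scale.
* For Gaussian entries, Koehler and Leung [KL1] proved the anticoncentration conjecture of Aaronson and Arkhipov [AA]. This gives $\log|\operatorname{Per}X|=\frac12\log N!+O_{\mathbb P}(\log N)$.

Aaronson's conjecture that the Gaussian permanent is asymptotically lognormal has remained open; see [Ri] for numerical tests. We prove it and show that the law is universal.

### New results

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. Put
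$$\alpha=2\ \text{ if }\mathbb F=\mathbb R,\qquad \alpha=1\ \text{ if }\mathbb F=\mathbb C,\qquad b=1/\alpha .$$
A standard $\mathbb F$-Gaussian $g$ has density proportional to $e^{-b|x|^2}$. Let $X$ be an $N\times N$ matrix whose entries are independent copies of an $\mathbb F$-valued variable $\xi$ with
$$\mathbb E|\xi|^4<\infty,\qquad \mathbb E\,\xi^p\bar\xi^{\,q}=\mathbb E\,g^p\bar g^{\,q}\quad(p+q\le3).\tag{A}$$
In the real case, the moment conditions say $\mathbb E\xi=\mathbb E\xi^3=0$ and $\mathbb E\xi^2=1$.

Let $\mathcal G(z)=\sum_{m\ge0}g_mz^m/\sqrt{m!}$, with independent standard $\mathbb F$-Gaussian coefficients. Let $\mathcal N$ be an independent real standard normal variable.

**Theorem 1.** *Under (A), there are random variables $\sigma_N>0$ such that*
$$\left(\frac{\log\sigma_N^2+\frac\alpha6\log N}{\sqrt{\frac\alpha3\log N}},\ \ \frac{\operatorname{Per}(zI-X)}{\sigma_N\sqrt{N!}}\right)\Longrightarrow(\mathcal N,\mathcal G(z)).$$
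*The second component converges in the topology of locally uniform convergence on $\mathbb C$.*

Evaluation at $0$ and Hurwitz's theorem give the two main consequences.

**Corollary 2.** *Assume (A).*

*(a) The permanent is asymptotically lognormal:*
$$\frac{\log\bigl(|\operatorname{Per}X|^2/N!\bigr)+\frac\alpha6\log N}{\sqrt{\frac\alpha3\log N}}\Longrightarrow\mathcal N .$$

*(b) The point process of roots of $\operatorname{Per}(zI-X)$ converges in distribution, in the vague topology, to the zero set of $\mathcal G$.*

For example, the permanent of a random sign matrix has modulus $\sqrt{N!}\,N^{-1/6+o(1)}$ with high probability. The law corresponding to (a) for the determinant has $\alpha/2$ and $\alpha$ in place of $\alpha/6$ and $\alpha/3$; see [NV].

The roots fill a disc of radius $\sqrt N$, so (b) is a limit on the scale of their spacing. For $\mathbb F=\mathbb C$, the limit is the planar Gaussian zero process [HKPV], which differs from the Ginibre eigenvalue process.

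The proof identifies $\sigma_N$ in the Gaussian case. Let $G$ have i.i.d. standard $\mathbb F$-Gaussian entries, and let $W=G^*G$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $W/N$, and write $\mathbb E_\lambda$ for conditional expectation given them.

For $|I|=|J|=m$, let $F_{I,J}$ be the permanent of $G$ with rows $I$ and columns $J$ deleted, divided by $\sqrt{(N-m)!}$. Put
$$Z=\mathbb E_\lambda|\operatorname{Per}G|^2/N!,\qquad \ell=\lceil\log^2N\rceil .$$

**Theorem 3.** *We have $(\log Z+\frac\alpha6\log N)/\sqrt{\frac\alpha3\log N}\Rightarrow\mathcal N$.*

*Moreover, let $(g_{I,J})$ be independent standard $\mathbb F$-Gaussians. With probability tending to one, simultaneously for all $F_a=F_{I_a,J_a}$ and $g_a=g_{I_a,J_a}$ with $|I_a|=|J_a|\le\ell$,*
$$\bigl|\mathbb E_\lambda F_1\bar F_2-Z\,\mathbb E g_1\bar g_2\bigr|\le N^{-1/13}Z,$$
$$\bigl|\mathbb E_\lambda F_1\bar F_2F_3\bar F_4-Z^2\,\mathbb E g_1\bar g_2g_3\bar g_4\bigr|\le N^{-1/13}Z^2 .$$

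For $X=G$, one may take $\sigma_N^2=Z$ in Theorem 1. In the complex case,
$$Z=h_N(W)\Big/\Bigl(N!\tbinom{2N-1}{N}^2\Bigr),$$
where $h_N$ is the complete homogeneous symmetric polynomial in the eigenvalues. Thus a quantity computable with polynomially many arithmetic operations predicts $|\operatorname{Per}G|^2$ up to an asymptotically $\mathrm{Exp}(1)$ factor.

We also obtain a local limit for two Hermitian ensembles, the chiral GOE and GUE.

**Corollary 4.** *Let $\mathcal H=\begin{pmatrix}0&G\\G^*&0\end{pmatrix}$. Locally uniformly in $z$,*
$$\frac{\operatorname{Per}(zN^{-1/2}I-\mathcal H)}{N!\,Z}\Longrightarrow |g|^2+\sum_{m\ge1}\frac{z^{2m}}{m!^2}.$$

We do not determine the local statistics away from the origin, or those of the ordinary GOE and GUE.

### Method and inputs

The fourth moment of the normalized permanent grows like $N^\alpha$, so an unconditional second-moment argument fails. We prove a duality formula, in the spirit of [Fy] and [Ne], that holds *conditionally on the singular values*. It shows that the singular values account for all of this growth. The scale $Z$ behaves like a likelihood ratio for a critical spike. As in the critical spherical spin glass [JKOP], it is governed by a determinant at the spectral edge.

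For universality, we apply Lindeberg's method to a norm containing all derivatives of the cofactors. This norm controls its own derivatives, so no prior anticoncentration estimate is needed.

Besides the classical theory of zonal polynomials, we use two results.

**(E1)** For each fixed $j$, the sequence $N^{2/3}(\lambda_j-4)$ is tight [RRV].

**(E2)** For fixed $x>0$ and $\zeta=4+xN^{-2/3}$, by [CL, Theorems 1.1 and 1.2],
$$\frac{\sum_j\log|\zeta-\lambda_j|-N-\frac x2N^{1/3}+\frac{\alpha-1}6\log N}{\sqrt{\frac\alpha3\log N}}\Longrightarrow\mathcal N .$$

Throughout, $M=bN$, $\varepsilon=1/100$, and $N$ is large. A quantity is *negligible* if it is $O(e^{-N^c})$ for some $c>0$.

## 2. Duality conditional on the singular values

For a partition $\mu$ with at most $r$ parts, let
$$\Delta_\mu(A)=\prod_{k\le r}(\det A_{[k]})^{\mu_k-\mu_{k+1}},\qquad L_\mu=\frac{\mathbb E_\lambda\Delta_\mu(W)}{\mathbb E\Delta_\mu(W)},$$
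where $A_{[k]}$ is the upper left $k\times k$ block. Then $L_\mu\ge0$ and $\mathbb EL_\mu=1$.

Let $V_r$ be the space of complex symmetric $r\times r$ matrices if $\mathbb F=\mathbb R$, and of all complex $r\times r$ matrices if $\mathbb F=\mathbb C$. Give it the Gaussian probability measure $d\gamma\propto e^{-\operatorname{Tr}SS^*}dS$. Let $C_\mu$ be the zonal polynomials over $\mathbb F$, normalized by $\sum_{|\mu|=k}C_\mu(A)=(\operatorname{Tr}A)^k$. We recall three standard facts [FK, Ch. XI], [Ja].

1. The holomorphic polynomials on $V_r$ form an orthogonal sum $\bigoplus_\mu\mathcal P_\mu$, with $\Delta_\mu\in\mathcal P_\mu$. The summands are inequivalent irreducible representations of the unitary action $S\mapsto USU^{\mathsf T}$, respectively $S\mapsto USU'$.
2. The reproducing kernel of $\mathcal P_\mu\subset L^2(\gamma)$ is $C_\mu(SS'^*)/|\mu|!$.
3. Let $U$ be Haar distributed on $O(N)$, respectively $U(N)$. For suitable constants $k_\mu$, we have $\mathbb E e^{2b\Re\operatorname{Tr}UA}=\sum_\mu k_\mu C_\mu(AA^*)$. For Hermitian $A,B$,
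$$\mathbb E\,C_\mu(AUBU^*)=\frac{C_\mu(A)C_\mu(B)}{C_\mu(I)},\qquad \mathbb E\,\Delta_\mu(UBU^*)=\frac{C_\mu(B)}{C_\mu(I)}.$$

Write $f_\mu$ for the component of a polynomial $f$ in $\mathcal P_\mu$.

Let $n\in\{2,4\}$ and $r=\alpha n/2$. Associate with $S\in V_r$ a symmetric $n\times n$ matrix $s$ as follows. In the real case, $s=\sqrt2S$. In the complex case, $s_{2c,2c'-1}=S_{cc'}$, and $s_{aa'}=0$ when $a\equiv a'\pmod 2$. Apart from these forced zeros, the entries of $s$ above the diagonal are independent standard complex Gaussians.

For $R\subset[n]$, let $\operatorname{Haf}s[R]$ be the sum over pairings of $R$ of the products of the corresponding entries. It equals $1$ for empty $R$ and $0$ for odd $|R|$.

**Lemma 5.** *Let $m_a=|I_a|=|J_a|$ for $a\le n$. Define*
$$f(S)=\prod_{a\le n}(N-m_a)!^{-1/4}\ \prod_{i\le N}\operatorname{Haf}s[R_i],\qquad R_i=\{a:i\notin I_a\},$$
*and define $f'$ in the same way from the $J_a$. Then*
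$$\mathbb E_\lambda\bigl[F_1\bar F_2\cdots F_{n-1}\bar F_n\bigr]=\sum_\mu L_\mu\langle f_\mu,f'_\mu\rangle .\tag{2.1}$$

*Proof.* Let $x,y\in\mathbb F^{N\times r}$. By bi-invariance of $G$ and fact 3, $\mathbb E_\lambda e^{2b\Re\operatorname{Tr}x^*Gy}$ is a sum of deterministic multiples of $L_\mu C_\mu(x^*x\,y^*y)$. Its expectation is $e^{b\operatorname{Tr}x^*xy^*y}$, which determines those multiples. With $e_x(S)=e^{\sqrt b\operatorname{Tr}Sx^*x}$, fact 2 gives
$$\mathbb E_\lambda e^{2b\Re\operatorname{Tr}x^*Gy}=\sum_\mu L_\mu\frac{C_\mu(b\,x^*x\,y^*y)}{|\mu|!}=\sum_\mu L_\mu\langle(e_x)_\mu,(e_y)_\mu\rangle .$$

In the real case, let $u_a,v_a$ be the columns of $x,y$. In the complex case, put $(u_{2c-1},u_{2c})=(\bar x_c,x_c)$ and $(v_{2c-1},v_{2c})=(y_c,\bar y_c)$. In both cases,
$$e_x=\exp\Bigl(\tfrac12\sum s_{aa'}\,u_a\cdot u_{a'}\Bigr),\qquad \overline{e_y}=\exp\Bigl(\tfrac12\sum\bar s_{aa'}\,v_a\cdot v_{a'}\Bigr).$$
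Extract the coefficient of $\prod_a\bigl(\prod_{i\notin I_a}u_{ai}\prod_{j\notin J_a}v_{aj}\bigr)$. This produces the permanents on the left and the hafnians on the right. ∎

In particular, the moment vanishes if some row belongs to an odd number of the $I_a$.

Let $\theta(S)=(\theta_1\ge\dots\ge\theta_r)$ be the eigenvalues of $SS^*$. They are $b$ times the squared singular values of $s$, with multiplicities halved in the complex case. Let $\Pi_\mu$ be the law of $\theta$ under $|\Delta_\mu|^2d\gamma/\|\Delta_\mu\|^2$. By Schur's lemma, for bounded $\varphi$,
$$\int\varphi(\theta)f\overline{f'}\,d\gamma=\sum_\mu\Pi_\mu(\varphi)\langle f_\mu,f'_\mu\rangle .\tag{2.2}$$

For $r\le4$ and $|\mu|\le2N$,
$$\Pi_\mu\bigl(|\theta-\mu|_\infty>N^{1/2+\varepsilon}\bigr)\quad\text{is negligible.}\tag{2.3}$$
Indeed, $|\Delta_\mu(S)|^2\le\prod\theta_i^{\mu_i}$. Also $\|\Delta_\mu\|^2\ge\prod\mu_i!$, because $\Delta_\mu$ contains the monomial $\prod S_{ii}^{\mu_i}$ with coefficient one. The density of $S$ is therefore at most
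$$C\prod_i\frac{\theta_i^{\mu_i}e^{-\theta_i}}{\mu_i!}\le C\prod_i\exp\Bigl(-\frac{(\theta_i-\mu_i)^2}{2\max(\theta_i,\mu_i)}\Bigr),$$
which proves (2.3).

Consequently, for any set $\mathcal M$ of such partitions,
$$\sum_{\mu\in\mathcal M}\|f_\mu\|^2\le2\int\mathbf 1\{\operatorname{dist}_\infty(\theta,\mathcal M)\le N^{1/2+\varepsilon}\}\,|f|^2d\gamma .\tag{2.4}$$

## 3. Asymptotics of the weights $L_\mu$

### 3.1. A good event

Fix a large constant $K$, and put
$$\eta=KN^{-2/3},\qquad\zeta=4+3\eta,\qquad c_j=\frac{\lambda_j}{\zeta-\lambda_j},\qquad D=\frac{(e\zeta^2/16)^N}{\prod_j|\zeta-\lambda_j|}.$$
By (E2),
$$\frac{\log D-\frac{\alpha-1}6\log N}{\sqrt{\frac\alpha3\log N}}\Longrightarrow\mathcal N .\tag{3.1}$$

**Lemma 6.** *There are events $\Omega_K$, determined by $\lambda$, such that $\lim_{K\to\infty}\liminf_N\mathbb P(\Omega_K)=1$ and the following hold on $\Omega_K$, with $C$ absolute:*

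1. *$|\lambda_j-4|\le\eta$ for $j\le30$;*
2. *$\sum c_j^2\le CN/\sqrt\eta$ and $\frac12N\sqrt\eta\le N-\sum c_j\le CN\sqrt\eta$;*
3. *$N^{-1}\le D\le N$, and $L_\mu\le N^5$ whenever $\mu$ has at most four parts and $|\mu|\le2N$.*

*Proof.* Property 1 follows from (E1). Property 3 follows from (3.1), Markov's inequality and a union bound.

For property 2, we use a loop equation as in [BMP]. Set $z_0=4+(2+i)\eta$ and
$$\mathfrak m(z)=\frac1N\sum_j\frac1{z-\lambda_j},\qquad P=z_0\bigl(\mathfrak m(z_0)-\tfrac12\bigr)^2-\frac{z_0-4}4,\qquad u=\frac{|\mathfrak m(z_0)-\frac12|}{\sqrt\eta}.$$
The eigenvalue density is proportional to $\prod\lambda_j^{b-1}e^{-bN\lambda_j}\prod_{i<j}|\lambda_i-\lambda_j|^{2b}$. Integration by parts along the field $\lambda_j/(z_0-\lambda_j)$ gives
$$bN^2\,\mathbb E|P|^2=-(1-b)\,\mathbb E\Bigl[\bar P\sum_j\frac{\lambda_j}{(z_0-\lambda_j)^2}\Bigr]-\mathbb E\sum_j\frac{\lambda_j}{z_0-\lambda_j}\,\partial_j\bar P .$$
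We have
$$\sum_j|z_0-\lambda_j|^{-2}=\frac{N|\Im\mathfrak m(z_0)|}{\eta}\le\frac{Nu}{\sqrt\eta},\qquad|\partial_jP|\le\frac{Cu\sqrt\eta}{N|z_0-\lambda_j|^2},$$
and $1+|P|/\eta\asymp1+u^2$. The two terms on the right are therefore at most $CN\sqrt\eta\,\mathbb E(1+u)^3$ and $C\eta^{-1}\mathbb Eu^2$ in modulus. Hence
$$\mathbb E|P/\eta|^2\le CK^{-3/2}\bigl(1+\mathbb E|P/\eta|^2\bigr).$$

For large $K$, this gives $\mathbb E|P/\eta|^2\le CK^{-3/2}$. Since $\Im\mathfrak m(z_0)<0$, with probability $1-O(K^{-3/2})$ we get
$$\bigl|\mathfrak m(z_0)-\tfrac12+\tfrac14\sqrt{(2+i)\eta}\bigr|\le\tfrac1{10}\sqrt\eta .$$
In particular, $u\le1$ and $\Re\mathfrak m(z_0)\le\frac12-\frac14\sqrt\eta$.

Property 1 implies $0<(\zeta-\lambda_j)^{-1}\le\Re(z_0-\lambda_j)^{-1}$ for every $j$. This gives the bound on $\sum c_j^2$, and also
$$\mathfrak m(\zeta)\le\tfrac12-\tfrac14\sqrt\eta,\qquad|\mathfrak m(\zeta)-\mathfrak m(z_0)|\le C\sqrt\eta .$$
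Finally, use $N-\sum c_j=N(2-\zeta\mathfrak m(\zeta))$. ∎

Until the end of Section 4, we fix a spectrum in $\Omega_K$. Constants may depend on $K$.

### 3.2. An auxiliary density

For $r\le2\alpha$, let $y_j$ be independent standard Gaussian vectors in $\mathbb F^r$. Let $p_r$ be the density of
$$\mathcal A=b\sum_jc_jy_jy_j^*$$
with respect to Lebesgue measure on the entries on and above the diagonal. The real dimension is $d_r=r+br(r-1)\le10$. Since $p_r$ depends only on eigenvalues, we also write $p_r(\theta)$.

**Lemma 7.** *With $d=d_r$,*
$$p_r(A)\le CN^{-2d/3}e^{-cN^{-2/3}\|A-MI\|},\qquad|\nabla p_r|\le CN^{-2(d+1)/3},\qquad p_r(MI)\ge cN^{-2d/3}.$$

*Proof.* We have $c_j\asymp N^{2/3}$ for $j\le30$. The characteristic function of $N^{-2/3}\mathcal A$ therefore has modulus
$$\prod_j|\det(I-iN^{-2/3}c_j\Xi)|^{-b}\le C(1+\|\Xi\|)^{-15}.$$
Fourier inversion bounds the rescaled density and its gradient.

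By Lemma 6 and Bernstein's inequality, $N^{-2/3}\|\mathcal A-MI\|$ has a uniform exponential tail. A bounded Lipschitz density with value $t$ at a point gives mass at least $ct^{d+1}$ to the unit ball around that point. This proves the first bound.

For the last bound, write $\mathcal A=\mathcal A'+\mathcal A''$, where $\mathcal A'$ contains the first 30 terms. Lemma 6 gives $MI-\mathbb E\mathcal A''=tI$ with $t\asymp N^{2/3}$. It also gives
$$\mathbb E\|\mathcal A''-\mathbb E\mathcal A''\|^2\le C_0K^{-3/2}t^2,$$
with $C_0$ absolute. For large $K$, the spectrum of $MI-\mathcal A''$ thus lies in $[t/2,3t/2]$ with probability at least $1/2$.

The joint density of $(N^{-1/3}\sqrt{bc_j}\,y_j)_{j\le30}$ dominates a constant multiple of a fixed isotropic Gaussian density. So the density of $N^{-2/3}\mathcal A'$ dominates a constant multiple of a fixed Wishart density. The latter is bounded below on compact sets of positive definite matrices. Convolving proves the claim. ∎

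### 3.3. Comparison of $L_\mu$ with $p_r$

Let $\mu$ have at most $r\le 2\alpha$ parts, with $rM-2\ell\le|\mu|\le rM$. Write $\delta_i=\mu_i-M$ for $i\le r$.

Call $\mu$ *near* if $\max|\delta_i|\le N^{2/3+\varepsilon}$, and *far* otherwise. Call a near partition *balanced* if $|\sum\delta_i^3|\le N^{11/6+4\varepsilon}$. Put
$$\kappa_r=(8\pi M)^{r/2}(4\pi M)^{br(r-1)/2}\asymp N^{d_r/2}.$$

**Lemma 8.** *The difference $L_\mu-\kappa_rD^{br}\,\Pi_\mu(p_r)$ is always $O(N^C)$. It is negligible for far $\mu$. For balanced $\mu$, it is*
$$O\bigl(N^{-1/6+4\varepsilon}N^{-d_r/6}D^{br}\bigr).$$

*Proof.* The first assertion follows from Lemmas 6 and 7. For the others, we use a Gaussian change of measure, as is usual for spherical integrals [GM].

Let $Y$ be an independent $N\times r$ standard Gaussian matrix. Its Gram–Schmidt decomposition gives
$$L_\mu=\frac{\mathbb E_Y\Delta_\mu(Y^*WY)}{(\mathbb E\Delta_\mu(W))^2},\qquad\mathbb E\Delta_\mu(W)=b^{-|\mu|}\prod_{i\le r}\frac{\Gamma(M+\mu_i-b(i-1))}{\Gamma(M-b(i-1))}.\tag{3.2}$$
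Diagonalize $W$ and rescale row $j$ of $Y$ by $(1-\lambda_j/\zeta)^{-1/2}$. This gives
$$\mathbb E_Y\Delta_\mu(Y^*WY)=\Bigl(\frac{N\zeta}b\Bigr)^{|\mu|}\prod_j\Bigl(1-\frac{\lambda_j}\zeta\Bigr)^{-br}\int_{A>0}\Delta_\mu(A)e^{-\operatorname{Tr}A}p_r(A)\,dA .$$

Use Cholesky coordinates $A=R^*R$. The measure $\Delta_\mu(A)e^{-\operatorname{Tr}A}dA$ has total mass
$$\pi^{br(r-1)/2}\prod_i\Gamma(\mu_i+1+b(r-i)).$$
After normalization, the entries of $R$ are independent. The off-diagonal ones are Gaussian, and $R_{ii}^2$ has the Gamma law of shape $\mu_i+1+b(r-i)$.

Let $\bar p_\mu$ be the mean of $p_r$ under this probability measure. The mean of $\|A-\operatorname{diag}\mu\|$ is $O(\sqrt N)$. Lemma 7 and (2.3) therefore give
$$\bar p_\mu=\Pi_\mu(p_r)+O(N^{-1/6+\varepsilon}N^{-2d_r/3}).\tag{3.3}$$

For any partition with all $r$ parts in $[M/2,4M]$, Stirling's formula turns the preceding identities into
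$$L_\mu=\kappa_rD^{br}\,\bar p_\mu\prod_{i\le r}(\zeta/4)^{\delta_i}\exp\Bigl(Mh(\mu_i/M)+O\bigl(\tfrac{1+|\delta_i|}N\bigr)\Bigr),\tag{3.4}$$
where
$$h(x)=\int_1^x\log\frac{4t}{(1+t)^2}\,dt=-\frac{(x-1)^3}{12}+O((x-1)^4).$$
For balanced $\mu$, the product in (3.4) is $1+O(N^{-1/6+4\varepsilon})$, since $\sum\delta_i=O(\ell)$. With (3.3), this proves the balanced case.

For far $\mu$, the quantity $\Pi_\mu(p_r)$ is negligible by (2.3) and Lemma 7. Also $\delta_1\ge\frac14N^{2/3+\varepsilon}$. Since $\Delta_\mu(A)\le\prod A_{ii}^{\mu_i}$ for $A>0$, formula (3.2) and Lemma 6 give
$$L_\mu\le C\prod_iL_{(\mu_i)}\le CN^{15}L_{(\mu_1)}.$$
On $[1,4]$ we have $h(x)\le-c(x-1)^3$. By (3.4) with $r=1$,
$$L_{(\mu_1)}\le N^C\exp(\eta\delta_1-c\delta_1^3/N^2),$$
which is negligible. ∎

## 4. Proof of Theorem 3

Put $Z_*=\kappa_\alpha D\,p_\alpha(MI)$. Since $d_\alpha=2\alpha-1$ and $d_{2\alpha}=6\alpha-2$, Lemma 7 gives
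$$Z_*\asymp N^{-(2\alpha-1)/6}D,\qquad N^{-d_{2\alpha}/6}D^2\asymp N^{-\alpha/3}Z_*^2 .\tag{4.1}$$

### Second moments

If $(I_1,J_1)\ne(I_2,J_2)$, the moment vanishes by Lemma 5. Otherwise $f=f'=s_{12}^{N-m_1}/\sqrt{(N-m_1)!}$.

Under $|f|^2d\gamma$, the variable $|s_{12}|^2$ is Gamma with shape $N-m_1+1$. The diagonal entries keep their original laws. Thus $\theta_i=M+O(N^{1/2+\varepsilon})$ outside a negligible set. By (2.4), the partitions that are not balanced carry negligible weight.

Now (2.1), (2.2) and Lemmas 7 and 8 give
$$\mathbb E_\lambda|F_1|^2=Z_*\bigl(1+O(N^{-1/12})\bigr).\tag{4.2}$$
In particular, this holds for $Z$. The central limit theorem for $\log Z$ follows from (3.1) and (4.1), on letting $N\to\infty$ and then $K\to\infty$.

### Fourth moments

**Step 1: locate the mass of $f$ and $f'$.** Let
$$H=s_{12}s_{34}+s_{13}s_{24}+s_{14}s_{23},\qquad k=N-4\ell,\qquad d\nu=\frac{|H|^{2k}}{k!^2}\,d\gamma .$$
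At least $k$ of the sets $R_i$ equal $[4]$. So $f=qH^k/k!$, where
$$q=\bigl(1+O(\ell^2/N)\bigr)\prod\operatorname{Haf}\bigl(s[R_i]/\sqrt N\bigr)$$
and the product is over the remaining $4\ell$ rows. Define $q'$ likewise.

Write $u=(s_{12},s_{13},s_{14})$ and $v=(s_{34},s_{24},s_{23})$. In the complex case the middle coordinates vanish, so in both cases $u,v\in\mathbb C^{\alpha+1}$. Put $\omega=u/|u|$ and $v=w\bar\omega+v^\perp$, with $v^\perp\perp\bar\omega$. Then $H=|u|w$.

It follows that $\nu$ has total mass $\binom{k+\alpha}\alpha$. After normalization, the following variables are independent:

* $\omega$, which is uniform on the unit sphere;
* $|u|^2$ and $|w|^2$, which are Gamma with shapes $k+\alpha+1$ and $k+1$;
* $|v^\perp|$ and the diagonal entries $s_{aa}$, which keep their laws under $\gamma$.

Let $\mathcal T$ be the set where $\bigl||u|-\sqrt N\bigr|$, $\bigl||w|-\sqrt N\bigr|$, $|v^\perp|$ and all $|s_{aa}|$ are at most $N^\varepsilon$. Its complement has negligible $\nu$-measure. Since $\int(|q|^4+|q'|^4)\,d\nu\le e^{C\ell}$, the complement is also negligible for $|f|^2d\gamma$ and $|f'|^2d\gamma$.

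On $\mathcal T$, each hafnian factor in $q,q'$ has modulus at most $1+O(N^{-1/2+\varepsilon})$. Hence $|q|,|q'|\le2$ there.

Put $t_p=|\omega_p|$. On $\mathcal T$, after multiplying rows and columns by phases, $s/\sqrt N$ is within $O(N^{-1/2+\varepsilon})$ of
$$\begin{pmatrix}0&t_1&t_2&t_3\\t_1&0&t_3&t_2\\t_2&t_3&0&t_1\\t_3&t_2&t_1&0\end{pmatrix}.$$
This matrix has singular values $|t_1\pm t_2\pm t_3|$. Hence the entries of $\theta$ are
$$M(t_1\pm t_2\pm t_3)^2+O(N^{1/2+\varepsilon}).\tag{4.3}$$

Let $\tau=10N^{-1/3+\varepsilon}$. Let $\mathcal W_p\subset\mathcal T$ be the set where both $t_{p'}$ with $p'\ne p$ are at most $\tau$, and let $\mathcal W=\bigcup_p\mathcal W_p$. The three disjoint sets correspond to the pairings $12|34$, $13|24$ and $14|23$. The second is empty in the complex case.

By (4.3), every point of $\mathcal T$ with $\theta_1\le M+2N^{2/3+\varepsilon}$ lies in $\mathcal W$. Also,
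$$\nu(\mathcal W)\le CN^\alpha\tau^{2\alpha}\le CN^{\alpha/3+4\varepsilon}.\tag{4.4}$$
On $\mathcal W_1$, the entries of $\theta$ are
$$M+2M(\pm t_2\pm t_3)+O(N^{1/2+\varepsilon}),\tag{4.5}$$
and similarly on the other pieces. The signs cancel in the sum of cubes, so $\sum(\theta_i-M)^3=O(N^{11/6+3\varepsilon})$ on $\mathcal W$.

**Step 2: replace the sum by an integral.** By Step 1 and (2.4), the near partitions satisfy $\sum\|f_\mu\|^2\le CN^{\alpha/3+4\varepsilon}$. The near, unbalanced partitions carry negligible weight. The same statements hold for $f'$.

Apply Lemma 8, Cauchy–Schwarz, (2.2) and (4.1) to (2.1). The error is $O(N^{-1/6+8\varepsilon}Z_*^2)$. Since $p_{2\alpha}(\theta)$ is negligible on $\mathcal T\setminus\mathcal W$, we obtain
$$\mathbb E_\lambda F_1\bar F_2F_3\bar F_4=\kappa_{2\alpha}D^2\int_{\mathcal W}q\overline{q'}\,p_{2\alpha}(\theta)\,d\nu+O(N^{-1/12}Z_*^2).\tag{4.6}$$

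**Step 3: identify the pairings.** On $\mathcal W_1$,
$$q\overline{q'}=\mathbf 1\{(I_1,J_1)=(I_2,J_2),\ (I_3,J_3)=(I_4,J_4)\}+O(\tau).\tag{4.7}$$
Indeed, if the indicator is zero, some factor of $q$ or $q'$ is $O(\tau)$. If it is one, use $H/N=s_{12}s_{34}/N+O(\tau^2)$. Both $q$ and $q'$ then equal
$$(s_{12}/\sqrt N)^{4\ell-m_1}(s_{34}/\sqrt N)^{4\ell-m_3}+O(\tau),$$
which has modulus $1+O(\tau)$. The other pieces give the other Wick pairings.

**Step 4: compute the weight of one pairing.** Let $B$ be the matrix of the $\mathbb F$-linear map $x\mapsto2M(\omega_3x+\omega_2\bar x)$ on $\mathbb C\cong\mathbb F^\alpha$. Its singular values are $2M|t_3\pm t_2|$. Thus the main terms in (4.5) are the eigenvalues of $\begin{pmatrix}MI&B\\B^*&MI\end{pmatrix}$.

The free coordinates among $(\omega_2,\omega_3)$ are uniform in the unit ball of $\mathbb C^\alpha$. Their density under $\nu$ is $(1+O(\ell/N))(N/\pi)^\alpha$. The map from these coordinates to $B\in\mathbb F^{\alpha\times\alpha}$ is a real-linear bijection with Jacobian $(4MN)^\alpha$.

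The diagonal $\alpha\times\alpha$ blocks of $\mathcal A$ are independent. Hence
$$\int p_{2\alpha}\begin{pmatrix}MI&B\\B^*&MI\end{pmatrix}dB=p_\alpha(MI)^2 .$$
This identity holds pointwise by the continuity and decay in Lemma 7.

The gradient bound in Lemma 7, together with (4.4), controls the error in (4.5). The decay bound lets us extend the integral to all $B$. Since $\kappa_{2\alpha}=(4\pi M)^\alpha\kappa_\alpha^2$, we get
$$\kappa_{2\alpha}D^2\int_{\mathcal W_1}p_{2\alpha}(\theta)\,d\nu=Z_*^2\bigl(1+O(N^{-1/12})\bigr).$$
By symmetry, each nonempty piece has this weight.

Combining this with (4.2), (4.6) and (4.7) proves the fourth-moment estimate on $\Omega_K$. As $K$ is arbitrarily large, Theorem 3 follows. ∎

Taking expectations in (2.1), the mass computation in Step 1 also gives, for every $m$,
$$\mathbb E|F_{I,J}|^4=\binom{N-m+\alpha}{\alpha}\le CN^2,\qquad |I|=|J|=m.\tag{4.8}$$

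## 5. The cofactors and their derivatives

Since $-\xi$ also satisfies (A), we work with $\operatorname{Per}(zI+X)$.

Let $\operatorname{cof}_j(z)$ be the permanent of $zI+X$ with row $1$ and column $j$ deleted. Define a matrix $T$, with rows $T_j$, by
$$T_{jm}=2^{-m}\sqrt{m!/N!}\ [z^m]\operatorname{cof}_j(z)\quad(j\le N,\ m\ge0),\qquad\sigma^2=\tfrac34\|T\|^2 .$$
From now on, all norms are Hilbert–Schmidt norms. The matrix $T$ does not depend on the first row of $X$.

For two matrices of this shape, put
$$[T,U]=\Bigl(\tfrac34\operatorname{Tr}T^*U,\ T^*U,\ (T_j^*U_j)_{j\le N}\Bigr),\qquad\mathbf o=\bigl(1,\ \operatorname{diag}(4^{-m})_{m\ge0},\ 0\bigr).$$
These are elements of a Hilbert direct sum, and $\|[T,U]\|\le2\|T\|\|U\|$. We aim to show that $[T,T]/\sigma^2\to\mathbf o$. This will give a central limit theorem in the first row.

For a word $\mathbf w=e_1\cdots e_n$ in matrix positions $e_i\in[N]^2$, let
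$$T^{\mathbf w}=N^{n/2}\,\partial_{e_1}\cdots\partial_{e_n}T .$$
Define
$$Q(\mathbf w,\mathbf u,\mathbf v)=[T^{\mathbf{wu}},T^{\mathbf{wv}}]-\mathbf 1\{\mathbf u=\mathbf v=\varnothing\}\,\sigma^2\mathbf o .$$

Let $\operatorname{Av}$ denote the average over independent random words $\mathbf w,\mathbf u,\mathbf v$ with independent uniform letters. The probability of length $n\ge0$ is proportional to $10^{-n}$ for $\mathbf w$, and to $20^{-n}$ for $\mathbf u$ and $\mathbf v$. Set
$$\Phi=\operatorname{Av}\|T^{\mathbf w}\|^4,\qquad\Psi=\operatorname{Av}\|Q(\mathbf w,\mathbf u,\mathbf v)\|^2 .$$

We always have $\Phi>0$, because some derivative of $T$ is a nonzero constant. The law of $\mathbf{wu}$ is at most a constant times that of $\mathbf w$, and empty words have fixed positive probability. Hence, for every matrix $X$,
$$\sigma^4+\Psi\le C\Phi,\qquad\bigl|\sqrt\Phi-\tfrac43\sigma^2\bigr|+\bigl\|[T,T]-\sigma^2\mathbf o\bigr\|\le C\sqrt\Psi .\tag{5.1}$$

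**Proposition 9.** *For $X=G$, we have $\sigma^2/Z\to1$ and $\Psi/\Phi\to0$ in probability.*

*Proof.* Let $\mathbf w$ have length $n$. Let $I_0$ consist of $1$ and the rows of $\mathbf w$, and let $J_0$ consist of $j$ and its columns. The entry $T^{\mathbf w}_{jm}$ vanishes unless $|I_0|=|J_0|=n+1\le N-m$. In that case,
$$T^{\mathbf w}_{jm}=\frac{2^{-m}\rho_n}{\sqrt N}\binom{N-n-1}m^{-1/2}\sum_{\substack{|I|=m\\I\cap(I_0\cup J_0)=\varnothing}}F_{I_0\cup I,\,J_0\cup I}.\tag{5.2}$$
Here $\rho_n^2=N^{n+1}(N-n-1)!/N!\le e^{n+1}$, and $\rho_n\to1$ for fixed $n$.

*A uniform bound.* The quantity $\Theta_k=\mathbb E_\lambda|F_{I,J}|^4$ depends only on $k=|I|$. With probability tending to one, Theorem 3 gives $\Theta_k\le4Z^2$ for $k\le\ell$, and $Z\ge N^{-1}$. By (4.8) and Markov's inequality, we may also assume $\Theta_k\le N^4$ for all $k$. We therefore work on an event where the estimates of Theorem 3 hold and
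$$\Theta_k\le4(1.01)^kZ^2\quad\text{for all }k.\tag{5.3}$$

In the fourth moment of (5.2), only quadruples of sets covering each index an even number of times contribute. There are at most $9^m\binom{N-n-1}m^2$ of them. This is Bonami's inequality $\mathbb EP^4\le9^m(\mathbb EP^2)^2$, applied to the elementary symmetric polynomial of degree $m$ in random signs. Hölder's inequality and (5.3) now give
$$\mathbb E_\lambda|T^{\mathbf w}_{jm}|^4\le CZ^2N^{-2}\,8^n(0.6)^m .\tag{5.4}$$
In particular, $\mathbb E_\lambda\|T^{\mathbf w}\|^4\le C8^nZ^2$.

*Reduction to fixed indices.* Call a triple of words *generic* if all its row and column indices, taken together, are distinct and differ from $1$. For fixed lengths, the nongeneric triples have probability $O(1/N)$. By (5.4) and dominated convergence, it suffices to prove, for generic triples of fixed lengths, that
$$\mathbb E_\lambda\bigl\|[T^{\mathbf{wu}},T^{\mathbf{wv}}]-\mathbf 1\{\mathbf u=\mathbf v=\varnothing\}Z\mathbf o\bigr\|^2=o(Z^2).\tag{5.5}$$
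Indeed, the case of empty words then gives $\mathbb E_\lambda|\sigma^2-Z|^2=o(Z^2)$. Consequently $\mathbb E_\lambda\Psi=o(Z^2)$, and (5.1) finishes the proof.

By (5.4), the third component contributes $O(Z^2/N)$ to (5.5). For the first two components, (5.4) allows us to restrict to bounded $m,m'$. It also allows us to discard $j=1$ and the finitely many $j$ occurring in the words.

*Comparison with independent Gaussians.* It remains to consider
$$\sum_j\overline{T^{\mathbf{wu}}_{jm}}\,T^{\mathbf{wv}}_{jm'}.$$
Expand its conditional mean and second absolute moment using (5.2). Compare them with the model in which each $F_{I,J}$ is replaced by $\sqrt Z\,g_{I,J}$.

Terms that violate row parity vanish in both models. For each $j$, at most $O(N^{\min(m,m')})$ terms remain in the mean. For each pair $j,j'$, at most $O(N^{m+m'})$ terms remain in the second moment. In both expansions, the sum of the absolute values of the remaining coefficients is therefore bounded. By Theorem 3, the two moments differ from those of the model by $o(Z)$ and $o(Z^2)$.

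For the retained indices, $I_0\cap J_0=\varnothing$. Hence $(I_0\cup I,J_0\cup I)$ determines $I_0$, $J_0$ and $I$. In the model, distinct entries (5.2) are thus independent Gaussians with variances $(1+o(1))4^{-m}Z/N$. The $L^2$ law of large numbers in $j$ proves (5.5). ∎

## 6. Universality

Put $s_N=\sqrt{\frac\alpha3\log N}$ and $\Lambda=(\frac12\log\Phi+\frac\alpha6\log N)/s_N$.

**Proposition 10.** *Under (A), $\Psi/\Phi\to0$ in probability and $\Lambda\Rightarrow\mathcal N$.*

*Proof.* For $X=G$, this follows from Theorem 3, Proposition 9 and (5.1). We transfer it to general entries.

**Step 1: deterministic inequalities.** For a position $e$, let
$$\Phi_e=\operatorname{Av}\|T^{\mathbf we}\|^4,$$
$$\Psi_e=\operatorname{Av}\bigl(\|Q(\mathbf we,\mathbf u,\mathbf v)\|^2+\|Q(\mathbf w,\mathbf ue,\mathbf v)\|^2+\|Q(\mathbf w,\mathbf u,\mathbf ve)\|^2\bigr).$$
Put $r_e=(\Phi_e/\Phi)^{1/4}$ and $w_e=(\Psi+\Psi_e)/\Phi$.

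Appending a uniform letter to a random word gives a law bounded by a constant times the original law. Therefore
$$\sum_er_e^4\le CN^2,\qquad\sum_ew_e\le CN^2\,\Psi/\Phi .\tag{6.1}$$
Write $Q_0$ for the scalar component of $Q$. Since $\frac34\|T^{\mathbf we}\|^2=\sigma^2+Q_0(\mathbf we,\varnothing,\varnothing)$, we also have
$$r_e^4\le C(1+w_e).\tag{6.2}$$

Add $x=\sqrt N\,y$ to the entry $e$. As $T$ is affine in each entry, $T^{\mathbf w}$ becomes $T^{\mathbf w}+yT^{\mathbf we}$. Denote the new values of $\Phi,\Psi$ by $\Phi(y),\Psi(y)$.

Both $\Phi(y)/\Phi$ and $\Psi(y)/\Phi$ are polynomials of degree at most four in $y,\bar y$. By Hölder's inequality, their coefficients of degree $k$ are $O(r_e^k)$.

In addition, *every coefficient of $\Psi(y)/\Phi$ is $O(w_e)$*. To see this, write $\chi=\mathbf 1\{\mathbf u=\mathbf v=\varnothing\}$. The coefficients of $y$, $\bar y$ and $|y|^2$ in the new $Q$ are, respectively,
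$$Q(\mathbf w,\mathbf u,\mathbf ve)-\chi Q_0(\varnothing,\varnothing,e)\mathbf o,$$
$$Q(\mathbf w,\mathbf ue,\mathbf v)-\chi Q_0(\varnothing,e,\varnothing)\mathbf o,$$
$$Q(\mathbf we,\mathbf u,\mathbf v)-\chi Q_0(e,\varnothing,\varnothing)\mathbf o .$$
Each has mean square norm at most $C\Psi_e$.

**Step 2: Taylor remainders.** For a function $U$ of the matrix, let $\operatorname{Rem}_U(y)$ be the difference between $U(y)$ and its cubic Taylor polynomial at $y=0$.

First take $U=\Psi/\Phi$. For all $y$, we have $|\operatorname{Rem}_U(y)|\le C(r_e|y|)^4$. This follows from Taylor's theorem when $r_e|y|\le c$, and from the boundedness of $U$ otherwise.

If $w_e\ge1$, then (6.2) makes this at most $Cw_e|y|^4$. If $w_e<1$, then $r_e\le C$. In that case, the bound on the coefficients of $\Psi(y)/\Phi$ gives a remainder at most $Cw_e|y|^4$ for $|y|\le c$. In all cases,
$$|\operatorname{Rem}_{\Psi/\Phi}(y)|\le CN^{-2}|x|^4\bigl(w_e+\mathbf 1\{|x|>c\sqrt N\}\bigr).\tag{6.3}$$

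Next take $U=\psi(\Lambda)$, where $\psi$ and its first four derivatives are bounded. For $r_e|y|\le c$, the derivatives of $U$ of order $1\le k\le4$ are $O(r_e^k/s_N)$.

For arbitrary $y$, Minkowski's inequality and (6.1) give
$$\Phi(y)/\Phi\le(1+r_e|y|)^4\le C(1+|x|)^4.$$
Exchanging the two matrices gives the same final bound for the reciprocal. Thus $|\Lambda(y)-\Lambda(0)|\le C\log(2+|x|)/s_N$. Considering $r_e|y|\le c$ and $r_e|y|>c$ separately, we obtain
$$|\operatorname{Rem}_{\psi(\Lambda)}(y)|\le CN^{-2}r_e^4|x|^4\min\Bigl(1,\frac{\log(2+|x|)}{s_N}\Bigr).\tag{6.4}$$

**Step 3: interpolation.** Let the entries of $X^t$ independently have the law of $\xi$ with probability $t$, and that of $g$ otherwise. For bounded $U$,
$$\frac d{dt}\mathbb EU(X^t)=\sum_e\mathbb E\,\delta_eU .$$
Here $\delta_eU$ is the mean of $U$ when entry $e$ is resampled as $\xi$, minus its mean when that entry is resampled as $g$.

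The quantity $\delta_eU$ is independent of $X^t_e$, and $\mathbb P(|X^t_e|\le2)\ge3/4$. Hence
$$\mathbb E|\delta_eU|\le\tfrac43\,\mathbb E\bigl[|\delta_eU|\,\mathbf 1\{|X^t_e|\le2\}\bigr].$$
On the event $|X^t_e|\le2$, expand around $X^t$, with $x=\xi-X^t_e$ or $x=g-X^t_e$. The cubic Taylor polynomials cancel by (A).

Using (6.1), (6.3), (6.4) and dominated convergence, we find, uniformly in $t$,
$$\Bigl|\frac d{dt}\mathbb E\frac\Psi\Phi(X^t)\Bigr|\le C\,\mathbb E\frac\Psi\Phi(X^t)+o(1),\qquad\Bigl|\frac d{dt}\mathbb E\,\psi(\Lambda(X^t))\Bigr|=o(1).$$
At $t=0$, we have $\mathbb E(\Psi/\Phi)\to0$, because the ratio is bounded. Gronwall's inequality proves the first assertion. Integrating the second estimate proves the second assertion. ∎

## 7. Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* Proposition 10 and (5.1) give $\sigma^2/\sqrt\Phi\to3/4$ in probability. Take $\sigma_N=\sigma$, redefined as $1$ on the event $\sigma=0$, whose probability tends to zero. Then $\log\sigma_N^2$ has the asserted limit law. Also, in probability,
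$$\frac{(T^*T)_{mm'}}{\sigma_N^2}\to4^{-m}\mathbf 1_{m=m'},\qquad\frac{\sum_j\|T_j\|^4}{\sigma_N^4}\to0 .\tag{7.1}$$

Put $Y_m=\sigma_N^{-1}\sum_jX_{1j}T_{jm}$. Expansion along the first row gives
$$\frac{\operatorname{Per}(zI+X)}{\sigma_N\sqrt{N!}}=\sum_{m\ge0}\frac{(2z)^m}{\sqrt{m!}}\Bigl(Y_m+\frac{zT_{1m}}{\sigma_N}\Bigr).$$
By (7.1), the contribution of the $T_{1m}$ tends to zero in probability, locally uniformly.

Condition on rows $2,\dots,N$, which determine $T$ and $\sigma_N$. By (7.1) and Lyapunov's theorem, the conditional law of any fixed initial segment of $(Y_m)$ converges in probability to that of $(2^{-m}g_m)$. In the complex case the limit is circular, because $\mathbb E\xi^2=0$. The limiting conditional law is deterministic, which gives independence from the limit of the normalized $\log\sigma_N^2$.

Finally, $\mathbb E\sum_m|Y_m|^2\le4/3$. By Cauchy–Schwarz, the tails of the series are small in probability on compact sets, uniformly in $N$. This proves the theorem. For $X=G$, Proposition 9 allows $\sigma_N^2$ to be replaced by $Z$. ∎

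*Proof of Corollary 4.* Let $A_m$ be the average of $|F_{I,J}|^2$ over $|I|=|J|=m$. Expansion in principal minors gives
$$\operatorname{Per}(zN^{-1/2}I-\mathcal H)=N!\sum_{m=0}^N\binom Nm\frac{z^{2m}}{N^m\,m!}\,A_m .$$
Theorem 1 gives $A_0/Z\Rightarrow|g|^2$. For fixed $m\ge1$, Theorem 3 and Chebyshev's inequality give $A_m/Z\to1$ in probability. By (5.3), with probability tending to one, $\mathbb E_\lambda A_m\le2(1.01)^mZ$ for all $m$. This controls the tail of the series on compact sets. ∎
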